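\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs,enumitem}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}\newcommand{\A}{\mathbb{A}}\newcommand{\F}{\mathbb{F}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\OO}{\mathrm{O}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSpin}{\mathrm{GSpin}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\pr}{\mathrm{pr}}\newcommand{\Tate}{\mathrm{Tate}}
\newcommand{\sS}{\mathscr{S}}\newcommand{\cH}{\mathcal{H}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}\newcommand{\fu}{\mathfrak{u}}
\setlist[enumerate]{label=(\roman*),leftmargin=*}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
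\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\title{On the Tate conjecture for orthogonal Shimura varieties at split primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an algebraic correspondence, the Pfaffian correspondence, on the reduction of an even-dimensional orthogonal Shimura variety at a split prime. It turns special cycles of middle dimension into new algebraic cycles. As an application, we prove the Tate conjecture, together with semisimplicity at the Tate eigenvalue, for the part of the middle cohomology attached to a tempered theta lift with general Satake parameter. The supersingular locus is too small to contribute at these primes. The reductions of special cycles span exactly half of the Tate classes, and their irreducible components span all of them.
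\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The \emph{Tate conjecture} predicts that Frobenius-invariant $\ell$-adic classes on a variety over a finite field come from algebraic cycles (see \cite{Jan90} for open varieties). On orthogonal Shimura varieties, Kudla's program seeks to obtain the cycles predicted by $L$-functions from \emph{special cycles} \cite{Kud97}. The arithmetic Siegel--Weil formula of Li--Zhang \cite{LZ22} computes intersections of special cycles along the supersingular locus of a good special fiber, and one step of its proof is the Tate conjecture for the components of that locus. This paper concerns the Tate conjecture for the special fiber itself.

The general method for producing Tate cycles on such fibers uses the basic locus. It is due to Tian--Xiao \cite{TX19}, Helm--Tian--Xiao \cite{HTX17} and Xiao--Zhu \cite{XZ17}, and was extended to splitting models by van den Hove \cite{vdH26}. For a quadratic space of signature $(2m,2)$ it applies when $p$ is \emph{inert}, that is, when the discriminant is not a square at $p$. The supersingular locus then has the middle dimension $m$. When $p$ is \emph{split}, this locus has dimension $m-1$ and contributes nothing.

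Nevertheless, new cycles should exist at split primes. The Satake parameter lies in $\SO_{2m+2}(\C)$, so its eigenvalue $1$ has even multiplicity. A Hecke eigenspace containing a special cycle should therefore acquire a second Tate class modulo every split prime. On the square of a modular curve ($m=1$) the graph of Frobenius supplies this class. For $m\ge2$ we know of no earlier general construction in the cuspidal cohomology. The main result of this paper gives one for all $m$, and shows that there are no further Tate classes.

\subsection{The Pfaffian correspondence}
Let $m\ge2$ and $n=2m$. Let $V$ be a quadratic space over $\Q$ of signature $(n,2)$, and $G=\SO(V)$. Let $p$ be an odd prime at which $V$ is split. Let $X/\F_p$ be the special fiber of the Shimura variety of $G$ at a small level $K$ which is hyperspecial at $p$. It is a finite \'etale quotient of the special fiber of a GSpin Shimura variety, and a rational reflection of $V$ induces an involution $r$ of $X$ (\S\ref{ss:shimura}).

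Write $\alpha_0^{\pm1},\dots,\alpha_m^{\pm1}$ for the Satake variables. The spherical Hecke algebra at $p$ contains the Pfaffian
\[
D=\prod_{j=0}^m(\alpha_j-\alpha_j^{-1}).
\]
Let $\overline D$ be the reduction modulo $p$ of the associated correspondence, and put $\Phi=p^{-m}\Fr$.

\begin{theorem}[Theorem \ref{thm:P}]\label{thm:intro1}
There is a unique algebraic correspondence $P$ on $X$, whose components are generically finite over both factors, such that
\[
(\Phi-\Phi^{-1})\circ P=\overline D .
\]
It commutes with Frobenius and with all Hecke correspondences, and it anticommutes with $r$.
\end{theorem}

We call $P$ the \emph{Pfaffian correspondence}. Both $\Phi-\Phi^{-1}$ and $\overline D$ kill every Tate class, but their ratio in general does not.

\subsection{The Tate conjecture for theta lifts}
Let $\ell\ne p$, and identify $\overline\Q_\ell$ with $\C$. For an irreducible admissible representation $\pi$ of $G(\A_f)$ with $\pi^K\ne0$, let $H_\pi$ be the $\pi$-isotypic part of the weight zero subspace of $H^n(X_{\overline\F_p},\overline\Q_\ell(m))$. Consider the subspaces
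\[
Z_\pi\subseteq A_\pi\subseteq\Tate_\pi\subseteq H_\pi .
\]
Here $Z_\pi$ is spanned by the $\pi$-components of the reductions of the special cycles $Z(T,\varphi)$ of codimension $m$ (\S\ref{ss:special}). The space $A_\pi$ is spanned by the $\pi$-components of the \emph{irreducible components} of these reductions, and consists of algebraic classes. Finally $\Tate_\pi$ is the \emph{generalized} eigenspace of Frobenius for the eigenvalue $1$.

Say that $\pi$ is \emph{$p$-general} if its Satake parameter at $p$ has eigenvalues
\[
1,\ 1,\ \beta_1^{\pm1},\dots,\beta_m^{\pm1},\qquad \beta_j\ne\pm1 .
\]
In this case put $c_p(\pi)=\prod_{j=1}^m(1-\beta_j^2)(1-\beta_j^{-2})\neq0$.

\begin{theorem}\label{thm:main}
Let $\pi$ be the finite part of a cuspidal automorphic representation of $G$ whose partial standard $L$-function $L^S(s,\pi)$ has a pole at $s=1$. Assume that $\pi$ is $p$-general and that $\pi_p$ is tempered. Then:
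\begin{enumerate}
\item Frobenius is the identity on $\Tate_\pi$, and
\[
\Tate_\pi=A_\pi=Z_\pi\oplus P(Z_\pi),\qquad \dim\Tate_\pi=2\dim Z_\pi .
\]
In particular, the Tate conjecture holds for $H_\pi$.
\item For $a,b\in Z_\pi$, the intersection pairing satisfies
\[
\langle a,Pb\rangle=0,\qquad \langle Pa,Pb\rangle=c_p(\pi)\,\langle a,b\rangle .
\]
\end{enumerate}
\end{theorem}

The pole is the condition which detects theta lifts from $\Sp_{2m}$. The basic examples are the lifts of Siegel cusp forms of genus $m$ and weight $m+1$. The proof uses neither the endoscopic classification nor a computation of the Galois representation $H_\pi$. The hypotheses at $p$ hold for many primes.

\begin{corollary}\label{cor:density}
Let $\pi$ be the finite part of a cuspidal representation such that $L^S(s,\pi)$ has a pole at $s=1$. Assume that $\pi$ transfers, at almost all primes, to $\mathbf 1\boxplus\tau_1\boxplus\dots\boxplus\tau_k$, where the $\tau_i$ are self-dual cuspidal representations of general linear groups whose infinitesimal characters together form $\{m,m-1,\dots,-m\}$. Then there is a number field $E$ with the following property. For all $p$ split completely in $E$, outside a set of density zero, Theorem \ref{thm:main} applies, and every class in $H_\pi$ fixed by a power of Frobenius is algebraic.
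\end{corollary}

The transfer assumed here is the one attached to a generic parameter in Arthur's classification \cite{Art13}.

\begin{remark}
Half of the argument needs neither cuspidality nor temperedness. For every $p$-general $\pi$, Frobenius is the identity on $\Tate_\pi$ and $\dim A_\pi\ge2\dim Z_\pi$ (Proposition \ref{prop:invertible}, Corollary \ref{cor:double}).
\end{remark}

\begin{remark}
We do not prove the Tate conjecture for all of $X$. For instance, a parameter which is a sum of two cuspidal representations of odd dimensions $\ge3$ also forces Tate classes at split primes, and in that case we have no special cycle to start from. Nor do we prove the arithmetic inner product formula over number fields, which is the long-term goal stated in \cite{LZ22}.
\end{remark}

\subsection{Strategy and novelty of the proof of Theorem \ref{thm:main}}
Write $H_\pi=\pi^K\otimes M_\pi$. The proof has three steps.

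First, the Hecke algebra of the Levi subgroup $\mathbb G_m\times\SO_n$ acts on the ordinary locus of $X$. This goes back to Faltings--Chai \cite{FC90}, and is the basis of the congruence relations proved by B\"ultel \cite{Bul02}, H.~Li \cite{Li18} and Lee \cite{Lee20}. The point for us is that this algebra is \emph{not} generated by Frobenius and the Hecke algebra of $G$. It also contains the Pfaffian $P$ of the Levi subgroup, which is invertible on $\Tate_\pi$.

Second, the conservation relation for theta lifts singles out an extension of $\pi$ to $\OO(V)(\A_f)$. The reflection then splits $M_\pi$ as $M_\pi^+\oplus M_\pi^-$. Special cycles lie in $M_\pi^+$, and $P$ exchanges the two summands.

Third, the whole of $M_\pi^+$ is spanned by special cycles. Here we follow the method of Bergeron--Millson--M\oe glin \cite{BMM17}, applied in the middle degree. Since $P$ embeds the Tate classes of $M_\pi^-$ into $M_\pi^+$, the same correspondence both constructs the new classes and bounds their number.

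Correspondences which exist only in characteristic $p$ are also central to \cite{XZ17}, and partial Frobenius operators are used to prove semisimplicity in \cite{Nek18}. What is new here is the use of the Pfaffian and its interaction with the reflection.

\subsection{The structure of the paper}
After fixing notations in \S\ref{s:not}, we study Hecke correspondences modulo $p$ in \S\ref{s:hecke} and construct $P$ in \S\ref{s:pf}. In \S\ref{s:refl} we apply $P$ to special cycles. In \S\ref{s:theta} we determine $M_\pi^+$. The main results are proved in \S\ref{s:proof}.

\section{Notations and Conventions}\label{s:not}

\subsection{Notations on Shimura varieties}\label{ss:shimura}
Let $V$, $G$, $p$ be as above, so that $V_p$ is a sum of $m+1$ hyperbolic planes. Fix a self-dual lattice $\Lambda_p\subseteq V_p$, and put $K_p=\SO(\Lambda_p)$. Fix $e\in V\cap\Lambda_p$ such that $(e,e)$ is positive and a unit at $p$. Let $r\in\OO(V)(\Q)$ be the reflection in $e$. We take $K=K_pK^p$ with $K^p$ sufficiently small and normalized by $r$. Such $K^p$ are cofinal.

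Let $\mathcal D$ be the space of oriented negative planes in $V_\R$. Let $\cX/\Z_{(p)}$ be the smooth integral canonical model \cite{Kis10,MP16} of
\[
G(\Q)\backslash\mathcal D\times G(\A_f)/K,
\]
and put $X=\cX_{\F_p}$. The scheme $\cX$ is the quotient of an integral model $\mathcal M$ for $\GSpin(V)$ by a finite group of central Hecke operators. The scheme $\mathcal M$ is finite over a Siegel modular scheme, and so carries the Kuga--Satake abelian scheme. The map $[z,g]\mapsto[rz,rgr^{-1}]$ comes from an automorphism of the Shimura datum preserving $K$. It therefore extends to an involution of $\cX$, again denoted by $r$.

The ordinary locus $X^{\rm ord}$ is open and dense. Since $V_p$ is split, the supersingular locus satisfies
\begin{equation}\label{eq:ss}
\dim X^{\rm ss}=m-1
\end{equation}
by \cite{HP17} (this is the case $t_{\max}=\dim V-2$ in \cite[\S4]{LZ22}).

\subsection{Notations on cohomology}\label{ss:coh}
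Smooth toroidal compactifications \cite{MP19} identify the cohomology of $X_{\overline\F_p}$ with that of $\cX(\C)$, compatibly with weights. Let $H^i_K$ be the weight $i$ subspace of the cohomology in degree $i$, and let $H^i=\varinjlim_K H^i_K$, the limit being over all levels on the generic fiber. Cycle classes of codimension $m$ lie in $H^n_K(m)$.

The space $H^i_K$ is the image of $L^2$-cohomology \cite[\S5]{HZ01}, which is the relative Lie algebra cohomology of the discrete spectrum \cite{BC83}. Hence $H^i$ is a semisimple admissible representation of $G(\A_f)$. Put
\[
M_\pi=\Hom_{G(\A_f)}(\pi,H^n(m)),\qquad H_\pi=\pi^K\otimes M_\pi .
\]
The projection of $H^n_K(m)$ onto $H_\pi$ is given by a Hecke operator. Cuspidal cohomology injects into $H^i$ and lies in the image of compactly supported cohomology \cite{Bor81}. The pairing $\langle\ ,\ \rangle$ is the Poincar\'e pairing on this image.

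\subsection{Notations on Hecke algebras}
Let $W$ be the Weyl group of type $D_{m+1}$. It acts on $\alpha_0,\dots,\alpha_m$ by permutations and by even numbers of inversions. Let $W'\subseteq W$ be the stabilizer of $\alpha_0$. Put
\[
\cH_p=\Q[\alpha_0^{\pm1},\dots,\alpha_m^{\pm1}]^W\subseteq
\cH_p'=\Q[\alpha_0^{\pm1},\dots,\alpha_m^{\pm1}]^{W'} .
\]
The Satake isomorphism identifies $\cH_p$ with the spherical Hecke algebra of $G(\Q_p)$. It identifies $\cH_p'$ with that of the Levi subgroup $\mathbb G_m\times\SO_n$ centralizing the Hodge cocharacter, normalized so that the inclusion is the twisted Satake homomorphism.

\subsection{Conventions}
A \emph{correspondence} on $X$ is an $n$-dimensional cycle on $X\times X$, with rational coefficients, whose support is proper over both factors. Correspondences are composed by the refined intersection product. They act on Chow groups and on cohomology, compatibly with composition, cycle classes and specialization. Being defined over $\F_p$, they preserve $H^i_K$.

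We write $\Fr$ for the graph of Frobenius, acting on cohomology by pullback. Frobenius is a finite flat universal homeomorphism of degree $p^n$. Hence $\Phi=p^{-m}\Fr$ is invertible, with inverse its transpose ${}^t\Phi$. The action of $\Phi$ on $H^n_K(m)$ is that of the geometric Frobenius.

\section{Hecke correspondences modulo a split prime}\label{s:hecke}

\subsection{Closures of Hecke correspondences}
Let $C\subseteq\cX_\Q\times\cX_\Q$ be the support of the Hecke correspondence attached to a finite union of double cosets in $K_p\backslash G(\Q_p)/K_p$. Let $\mathcal C\subseteq\cX\times\cX$ be its Zariski closure. The following lemma is known (cf. \cite{Bul02,Li18}). We include the proof, since its finiteness assertion is used again later.

\begin{lemma}\label{lem:closure}
\leavevmode
\begin{enumerate}
\item Both projections $\mathcal C\to\cX$ are proper. The two projections of a point of $\mathcal C_{\F_p}$ lie in the same Newton stratum.
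\item Both projections are finite over $\cX\setminus X^{\rm ss}$.
\item The part of $\mathcal C_{\F_p}$ over $X\setminus X^{\rm ord}$ has dimension less than $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The double cosets lift to $\GSpin(V)(\Q_p)$, so we may replace $\cX$ by $\mathcal M$. A point $(x,y)$ of $C$ comes with a $p$-power quasi-isogeny of bounded size between the Kuga--Satake varieties at $x$ and $y$, which preserves the tensors.

Suppose that $x$ extends over a discrete valuation ring. Then the abelian variety at $y$ has good reduction, so $y$ extends, because $\mathcal M$ is finite over the Siegel scheme. The quasi-isogeny extends as well. It preserves the crystalline tensors by the comparison isomorphism. This proves (i).

Fix $x\in\mathcal M(\overline\F_p)$ with Newton point $b$. Each $(x,y)\in\mathcal C(\overline\F_p)$ lifts to characteristic zero. Thus the Dieudonn\'e lattice of $y$ gives a point in a bounded part of the affine Deligne--Lusztig variety $X_\mu(b)$ (cf. \cite[\S1]{Kis17}). This point determines the image of $y$ in the Siegel scheme, and so determines $y$ up to finitely many choices. The pair $(D_{m+1},\omega_1^\vee)$ is fully Hodge--Newton decomposable, so $\dim X_\mu(b)=0$ for non-basic $b$ \cite{GHN19}. The fiber over a non-supersingular $x$ is therefore finite. With (i) this proves (ii).

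By (ii), the part over $X\setminus(X^{\rm ord}\cup X^{\rm ss})$ has dimension at most $n-1$. By (i) and \eqref{eq:ss}, the part over $X^{\rm ss}$ has dimension at most $2(m-1)=n-2$. This proves (iii).
\end{proof}

\subsection{The Hecke algebra of the Levi subgroup}
For $f\in\cH_p$, let $\overline f$ be the specialization to $X$ of the associated Hecke correspondence. We use the congruence relation on the ordinary locus in the following form.

\begin{theorem}[Faltings--Chai, B\"ultel, Moonen, Hong]\label{thm:ord}
There is an algebra homomorphism $h^{\rm ord}$ from $\cH_p'$ to the algebra of finite correspondences on $X^{\rm ord}$ such that:
\begin{enumerate}
\item $h^{\rm ord}(f)=\overline f|_{X^{\rm ord}}$ for $f\in\cH_p$;
\item $h^{\rm ord}(\alpha_0)=\Phi|_{X^{\rm ord}}$;
\item each $h^{\rm ord}(f)$, $f\in\cH'_p$, is supported on some $\mathcal C_{\F_p}$.
\end{enumerate}
\end{theorem}

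For Shimura varieties of Hodge type see \cite[\S5]{Hon19}, which follows \cite[Chapter VII]{FC90}, \cite{Bul02} and \cite[\S4.2]{Moo04}. The statement is also reviewed in \cite[\S4]{Li18}. In these references the homomorphism takes values in cycles on the scheme of ordinary $p$-isogenies over $\mathcal M$. We push these cycles forward to $\mathcal M\times\mathcal M$ and divide by the central Hecke operators, with which they commute. Property (iii) holds because an isogeny of ordinary points lifts to their canonical lifts.

\begin{corollary}\label{cor:h}
Let $h(f)$ be the closure of $h^{\rm ord}(f)$ in $X\times X$. Then $h$ is an algebra homomorphism from $\cH_p'$ to correspondences on $X$. It satisfies $h(f)=\overline f$ for $f\in\cH_p$, and $h(\alpha_0)=\Phi$.
\end{corollary}

\begin{proof}
Each $h(f)$ is a correspondence by Lemma \ref{lem:closure} (i). The product $h(f)h(f')$ is an $n$-dimensional cycle class on the set-theoretic composite of the two supports. This composite inherits properties (i) and (ii) of Lemma \ref{lem:closure}, and hence also (iii). So it has dimension at most $n$, and an $n$-dimensional cycle class on it is determined by its restriction to the ordinary locus. The same holds for $\overline f$ and $\Phi$. Now apply Theorem \ref{thm:ord}.
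\end{proof}

\begin{corollary}\label{cor:eigen}
Every eigenvalue of $\Phi$ on the $\pi$-isotypic part of $H^i_K$ is an eigenvalue of the Satake parameter of $\pi_p$.
\end{corollary}

\begin{proof}
The polynomial $\prod_{j=0}^m(x-\alpha_j)(x-\alpha_j^{-1})\in\cH_p[x]$ vanishes at $x=\alpha_0$.
\end{proof}

\section{The Pfaffian correspondence}\label{s:pf}

\subsection{Construction and symmetries}

\begin{definition}
The element $\prod_{j=1}^m(\alpha_j-\alpha_j^{-1})$ lies in $\cH_p'$. Define the \emph{Pfaffian correspondence} to be
\[
P=h\Bigl(\prod_{j=1}^m(\alpha_j-\alpha_j^{-1})\Bigr).
\]
\end{definition}

The symmetries of $P$ will be deduced from those of $D$ in characteristic zero, by the following cancellation law.

\begin{lemma}\label{lem:cancel}
Let $\Gamma$ be a correspondence whose components are generically finite over both factors. If $(\Phi-\Phi^{-1})\Gamma=0$, then $\Gamma=0$.
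\end{lemma}

\begin{proof}
Composition with $\Phi^{\pm1}$ is a positive multiple of pushforward or pullback along Frobenius on one factor, say the first. It permutes the irreducible subvarieties of $(X\times X)_{\overline\F_p}$, up to positive multiplicities.

Suppose that $\Phi^2\Gamma=\Gamma\ne0$. Then some geometric component $Y$ of $\Gamma$ is stable under $\Fr^k\times1$ for some $k\ge1$. Let $(x,y)$ be a geometric generic point of $Y$. The fiber of $Y$ over $y$ is finite and stable under $\Fr^k$. So $x$ is fixed by a power of Frobenius, and is defined over $\overline\F_p$. This is impossible, since $x$ is a generic point of $X$.
\end{proof}

\begin{theorem}\label{thm:P}
The correspondence $P$ is the unique one, with components generically finite over both factors, which satisfies
\begin{equation}\label{eq:PD}
(\Phi-\Phi^{-1})P=\overline D .
\end{equation}
It commutes with $\Phi$ and with all Hecke correspondences. Moreover
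\[
rPr^{-1}=-P,\qquad {}^tP=(-1)^mP .
\]
\end{theorem}

\begin{proof}
Equation \eqref{eq:PD} and the commutation with $\Phi$ and $\cH_p$ follow from Corollary \ref{cor:h}. Uniqueness follows from Lemma \ref{lem:cancel}.

A prime-to-$p$ Hecke correspondence $t$ commutes with $\Phi$ and $\overline D$. Hence $\Phi-\Phi^{-1}$ kills $tP-Pt$, and so $tP=Pt$.

At $p$, the element $r$ differs by an element of $K_p$ from the reflection exchanging the last pair of a hyperbolic basis of $\Lambda_p$. The latter preserves the standard Borel subgroup and torus, and acts on $\cH_p$ by $\alpha_m\mapsto\alpha_m^{-1}$. Thus $r\overline Dr^{-1}=-\overline D$. The involution $r$ is defined over $\F_p$, so it commutes with $\Phi$. Hence $\Phi-\Phi^{-1}$ kills $rPr^{-1}+P$, which therefore vanishes.

Finally, transposition acts on $\cH_p$ by inverting all the $\alpha_j$, so ${}^t\overline D=(-1)^{m+1}\overline D$. Transposing $P(\Phi-\Phi^{-1})=\overline D$ gives $(\Phi-\Phi^{-1})\,{}^tP=(-1)^m\overline D$. The last formula follows by uniqueness.
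\end{proof}

\subsection{The action on Tate classes}
Since $P$ and $\Phi$ commute with the Hecke algebra of level $K$, they act on $H_\pi=\pi^K\otimes M_\pi$ through $M_\pi$. Let $M_{\pi,1}$ be the generalized eigenspace of $\Phi$ for the eigenvalue $1$, so that $\Tate_\pi=\pi^K\otimes M_{\pi,1}$.

\begin{proposition}\label{prop:invertible}
Assume that $\pi$ is $p$-general. Then on $M_{\pi,1}$ we have
\[
\Phi=1,\qquad P^2=(-1)^mc_p(\pi).
\]
In particular $P$ is invertible on $M_{\pi,1}$.
\end{proposition}

\begin{proof}
Put $u_j=\alpha_j+\alpha_j^{-1}$, so that $P^2=h(\prod_{j=1}^m(u_j^2-4))$. A symmetric polynomial in $u_1,\dots,u_m$ is a polynomial in $u_0$ whose coefficients are symmetric in $u_0,\dots,u_m$. These coefficients lie in $\cH_p$ and act on $M_\pi$ by scalars. Hence $P^2=R(\Phi+\Phi^{-1})$ on $M_\pi$, for a polynomial $R\in\C[x]$ with
\[
R(2)=\prod_{j=1}^m(\beta_j-\beta_j^{-1})^2=(-1)^mc_p(\pi)\ne0 .
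\]
On $M_{\pi,1}$ the operator $\Phi+\Phi^{-1}-2$ is nilpotent, so $P$ is invertible there.

The operator $D$ acts on $\pi_p^{K_p}$ by zero, since $1$ is a Satake eigenvalue. By \eqref{eq:PD}, it follows that $\Phi^2=1$ on $M_{\pi,1}$. As $\Phi$ is unipotent on this space, $\Phi=1$. Then $P^2=R(2)$.
\end{proof}

\section{Special cycles and the reflection}\label{s:refl}

\subsection{Special cycles and their reductions}\label{ss:special}
Let $\sS=\sS(V(\A_f)^m)$, on which $\OO(V)(\A_f)$ acts linearly. Let $T\in\mathrm{Sym}_m(\Q)$ be positive definite, and let $\varphi\in\sS^K$. Kudla's \emph{special cycle} $Z(T,\varphi)$ is the cycle of codimension $m$ on $\cX_\Q$ whose pullback to $\mathcal D\times\{g\}$ is
\[
\sum_{x\in V^m,\ (x,x)=T}\varphi(g^{-1}x)\,\mathcal D_x,\qquad \mathcal D_x=\{z\in\mathcal D:z\perp x\}.
\]
It is defined over $\Q$ \cite{Kud97}, so its class is fixed by Frobenius. As the level varies, these classes give maps $\sS\to H^n(m)$. The displayed formula shows that the maps commute with $G(\A_f)$ and with $r$.

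Let $A\subseteq H^n_K(m)$ be spanned by the classes of the irreducible components of $\mathcal Z_{\F_p}$, where $\mathcal Z\subseteq\cX$ runs over the closures of the supports of the $Z(T,\varphi)$. These components have dimension $m$.

\begin{lemma}\label{lem:components}
The space $A$ is stable under $h(\cH_p')$ and under all Hecke operators. In particular, its projection $A_\pi$ to $H_\pi$ is contained in $A$ and is stable under $P$.
\end{lemma}

\begin{proof}
For prime-to-$p$ Hecke operators this is clear, as they are finite \'etale on $\cX$. Let $Y$ be a component of $\mathcal Z_{\F_p}$, and let $\Gamma$ be a correspondence supported on $\mathcal C_{\F_p}$. Then $\Gamma_*Y$ is an $m$-dimensional cycle class on the closed set
\[
Y'=\pr_2(\mathcal C\cap\pr_1^{-1}Y).
\]
Let $\mathcal Z'$ be the closure of $\pr_2(C\cap\pr_1^{-1}\mathcal Z_\Q)$. It is again the closure of the support of a special cycle. By \eqref{eq:ss} it suffices to show that $Y'\subseteq\mathcal Z'_{\F_p}\cup X^{\rm ss}$.

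Let $c\in\mathcal C$ with $\pr_1(c)\in Y$. If $\pr_1(c)$ is supersingular, so is $\pr_2(c)$. Otherwise we work over the normal scheme $\cX\setminus X^{\rm ss}$. By Lemma \ref{lem:closure} (ii), each irreducible component of $\mathcal C$ is finite and surjective over a connected component of this scheme. By going-down, $c$ is a specialization of a point of $\mathcal C$ lying over a generic point of $\mathcal Z$. Hence $\pr_2(c)\in\mathcal Z'$.
\end{proof}

\subsection{Representations of theta type}
Let $v$ be a finite place, and $\Pi$ an irreducible admissible representation of $\OO(V_v)$. Then $\Pi$ is self-dual \cite[Chapter 4]{MVW87}. Let $j(\Pi)$ be the least $j$ such that $\Pi$ is a quotient of $\sS(V_v^j)$. The conservation relation \cite{SZ15} states that
\begin{equation}\label{eq:cons}
j(\Pi)+j(\Pi\otimes\det)=\dim V=2m+2 .
\end{equation}

\begin{definition}
Say that $\pi$ is of \emph{theta type} if $\Hom_{G(\A_f)}(\sS,\pi)\ne0$.
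\end{definition}

\begin{lemma}\label{lem:extension}
Let $\pi$ be of theta type. Then $\pi$ has a unique extension $\pi^+$ to $\OO(V)(\A_f)$ for which every $G(\A_f)$-map $\sS\to\pi$ is $\OO(V)(\A_f)$-equivariant. The representation $\pi^+$ is self-dual. For no finite $v$ is $\pi_v^+\otimes\det$ a quotient of $\sS(V_v^m)$.
\end{lemma}

\begin{proof}
Each $\pi_v$ is a quotient of $\sS(V_v^m)$. By Frobenius reciprocity, so is some irreducible representation $\pi_v^+$ of $\OO(V_v)$ containing $\pi_v$. By \eqref{eq:cons}, $\pi_v^+\otimes\det$ is not such a quotient. In particular $\pi_v^+\not\cong\pi_v^+\otimes\det$, so $\pi_v^+$ restricts irreducibly to $\SO(V_v)$ and extends $\pi_v$. In the decomposition
\[
\Hom_{\SO(V_v)}(\sS(V_v^m),\pi_v)=\Hom_{\OO(V_v)}(\sS(V_v^m),\pi_v^+)\oplus\Hom_{\OO(V_v)}(\sS(V_v^m),\pi_v^+\otimes\det)
\]
the second summand vanishes. Hence every $G(\A_f)$-map $\sS\to\pi$ is equivariant for each $\OO(V_v)$.

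Fix a lattice $\Lambda\subseteq V$. Every vector of $\sS$ is fixed by $\OO(\Lambda_v)$ for almost all $v$. The same is then true in its quotient $\pi$. So $\pi^+=\bigotimes_v'\pi_v^+$ is well defined, and it has the stated properties.
\end{proof}

For $\pi$ of theta type, $r$ preserves $\pi\otimes M_\pi\subseteq H^n(m)$. Its action has the form
\[
r=\pi^+(r)\otimes r_M
\]
for an involution $r_M$ of $M_\pi$. Let $M_\pi^\pm$ be the eigenspaces of $r_M$. By Theorem \ref{thm:P},
\begin{equation}\label{eq:swap}
\Phi(M_\pi^\pm)=M_\pi^\pm,\qquad P(M_\pi^\pm)\subseteq M_\pi^\mp .
\end{equation}

\subsection{New cycles from special cycles}
For each $T$, let $z_T:\sS\to\pi\otimes M_\pi$ be the $\pi$-component of the special cycle class. The sum of the images of the $z_T$ is a $G(\A_f)$-submodule. It therefore equals $\pi\otimes M_\pi^{\rm sp}$ for a subspace $M_\pi^{\rm sp}\subseteq M_{\pi,1}$, and $Z_\pi=\pi^K\otimes M_\pi^{\rm sp}$.

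\begin{lemma}\label{lem:plus}
If $M_\pi^{\rm sp}\ne0$, then $\pi$ is of theta type and $M_\pi^{\rm sp}\subseteq M_\pi^+$.
\end{lemma}

\begin{proof}
The first assertion is clear. For $\varphi\in\sS$, Lemma \ref{lem:extension} and \S\ref{ss:special} give
\[
(\pi^+(r)\otimes1)\,z_T(\varphi)=z_T(r\varphi)=(\pi^+(r)\otimes r_M)\,z_T(\varphi).
\]
So $r_M$ is the identity on $M_\pi^{\rm sp}$.
\end{proof}

\begin{corollary}\label{cor:double}
For every $p$-general $\pi$, the operator $P$ is injective on $Z_\pi$, and $Z_\pi\oplus P(Z_\pi)\subseteq A_\pi$.
\end{corollary}

\begin{proof}
Injectivity follows from Proposition \ref{prop:invertible}. The sum is direct by Lemma \ref{lem:plus} and \eqref{eq:swap}. It lies in $A_\pi$ by Lemma \ref{lem:components}.
\end{proof}

\section{Special cycles in the cuspidal cohomology}\label{s:theta}

In this section $\pi$ is the finite part of a cuspidal representation, $\pi_p$ is unramified and tempered, and $L^S(s,\pi)$ has a pole at $s=1$. Our goal is the following.

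\begin{proposition}\label{prop:span}
The representation $\pi$ is of theta type, and $M_\pi^{\rm sp}=M_\pi^+$.
\end{proposition}

\subsection{Concentration in the middle degree}

\begin{lemma}\label{lem:middle}
The $\pi$-isotypic part of $H^i$ consists of cuspidal classes. It vanishes for $i\ne n$.
\end{lemma}

\begin{proof}
A non-cuspidal discrete automorphic representation has a nonzero cuspidal constant term along a proper parabolic subgroup. The exponents of this term are not unitary, by the square-integrability criterion \cite[I.4.11]{MW95}. Its Satake parameters therefore cannot have all their eigenvalues on the unit circle. Hence $\pi$ occurs only in the cuspidal part of the discrete spectrum.

By Corollary \ref{cor:eigen}, the eigenvalues of $\Fr$ on the $\pi$-isotypic part of $H_K^i$ have absolute value $p^m$. Since $H^i_K$ has weight $i$, this part vanishes unless $i=2m$.
\end{proof}

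\subsection{Theta lifts}\label{ss:lifts}
An \emph{automorphic sign character} of $\OO(V)(\A)$ is a product $\prod_{v\in\Sigma}\det_v$, where $\Sigma$ is a finite set of places of even cardinality. We use the following case of \cite[Theorem 1.1]{GJS09}, which extends work of Kudla--Rallis and M\oe glin.

\begin{theorem}[Ginzburg--Jiang--Soudry]\label{thm:GJS}
Let $\Pi$ be an irreducible cuspidal automorphic representation of $\OO(V)(\A)$ such that $L^S(s,\Pi)$ has a pole at $s=\frac12\dim V-m=1$. Then for some automorphic sign character $\epsilon$, the global theta lift of $\Pi\otimes\epsilon$ to $\Sp_{2m}$ is nonzero.
\end{theorem}

Every cusp form on $G(\A)$ is the restriction of one on $\OO(V)(\A)$. So we may apply the theorem to some $\Pi$ whose finite part contains $\pi$. Then $\Pi_f\otimes\epsilon_f$ is a quotient of $\sS$. By \eqref{eq:cons} its local components restrict irreducibly to the special orthogonal groups, so its restriction is $\pi$. Thus $\pi$ is of theta type.

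Choose a base point of $\mathcal D$ orthogonal to $e$. It gives a maximal compact subgroup $K_\infty=\OO(n)\times\OO(2)$ of $\OO(V_\R)$ with $r\in\OO(n)$, and a Cartan decomposition $\fg=\mathfrak k\oplus\fp$ with $\fp=\C^n\otimes\C^2$. Let $\mathcal A_0$ be the space of cusp forms on $G$, and put
\[
\mathcal U=\Hom_{G(\A_f)}(\pi,\mathcal A_0).
\]
We let $r$ act on $u\in\mathcal U$ by $(ru)(v)(g)=u(\pi^+(r)v)(rgr)$. This makes $\mathcal U$ a direct sum of irreducible unitary $(\fg,K_\infty)$-modules. Let $\mathcal U_0$ be the part killed by the Casimir operator. By Lemma \ref{lem:middle},
\begin{equation}\label{eq:Mplus}
M_\pi=\Hom_{\SO(n)\times\SO(2)}(\wedge^n\fp,\mathcal U_0),\qquad
M_\pi^+=\Hom_{\OO(n)\times\SO(2)}(\wedge^n\fp,\mathcal U_0).
\end{equation}

Let $\mathcal F=\C[\mathrm M_{n\times m}]\otimes\C[\mathrm M_{2\times m}]$ be the Fock model of the Weil representation of $\OO(V_\R)\times\Sp_{2m}(\R)$. For $\phi\in\mathcal F\otimes\sS$ and $f\in\mathcal A_0$, consider the automorphic form on $\Sp_{2m}$ given by
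\[
I(\phi,f)(g')=\int_{G(\Q)\backslash G(\A)}\theta(g',g;\phi)f(g)\,dg .
\]

\begin{lemma}\label{lem:nonzero}
Let $\Pi_\infty\subseteq\mathcal U$ be an irreducible $(\fg,K_\infty)$-submodule. Then $I$ is nonzero and $(\fg,K_\infty)$-invariant on $(\mathcal F\otimes\sS)\times(\Pi_\infty\otimes\pi)$.
\end{lemma}

\begin{proof}
Evaluation at the identity is an $\OO(V)(\Q)$-invariant functional on $\Pi=\Pi_\infty\otimes\pi^+$. It realizes $\Pi$ as a cuspidal representation of $\OO(V)(\A)$, whose forms restrict to the given ones on $G(\A)$. Let $\epsilon$ be as in Theorem \ref{thm:GJS}. By Lemma \ref{lem:extension}, $\epsilon$ is trivial at all finite places. Being automorphic, it is trivial. So $\Pi$ has a nonzero theta lift. That lift is an average of translates of $I$, and hence $I\ne0$.

The pairing $I$ is invariant under $G(\A)$ and under $r\in\OO(V)(\Q)$. By Lemma \ref{lem:extension} it is invariant under $\OO(V)(\A_f)$. Hence it is invariant under $r\in\OO(V_\R)$.
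\end{proof}

\subsection{The archimedean component}\label{ss:arch}
Irreducible representations of $\OO(n)$ and $\OO(2)$ are indexed by Young diagrams in the usual way. The \emph{degree} of a $K_\infty$-type is the least degree in which it occurs in $\mathcal F$. We recall three facts from \cite{KV78} and \cite[\S\S3--4]{How89} (see also \cite{Pau05}).
\begin{enumerate}[label=(F\arabic*)]
\item A $K_\infty$-type occurs in $\mathcal F$ if and only if each of its two diagrams has at most $m$ rows. Its degree is the total number of boxes.
\item It occurs in the space of joint harmonics if and only if the two diagrams together have at most $m$ rows.
\item Let $\Pi_\infty$ be irreducible, and let $B$ be a nonzero $(\fg,K_\infty)$-invariant, $\mathfrak{sp}_{2m}$-equivariant map from $\mathcal F\otimes\Pi_\infty$ to an $\mathfrak{sp}_{2m}$-module. Let $\mu$ be a $K_\infty$-type of minimal degree in $\Pi_\infty$. Then $\mu$ occurs in the joint harmonics, and $B$ is nonzero on $\mathcal J_\mu\otimes\Pi_\infty$, where $\mathcal J_\mu$ is the $\mu$-isotypic part of the joint harmonics.
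\end{enumerate}
The last statement is Howe's lemma that the harmonics of minimal degree generate the full theta lift.

From now on put $\mu=(2^m)\boxtimes\mathbf 1$. The space $\mathcal J_\mu$ is a single copy of $\mu$. It is generated by $\det\bigl((w_i,z_j)\bigr)^2$, where $w_1,\dots,w_m$ is a basis of a maximal isotropic subspace of $\C^n$, and $z_1,\dots,z_m$ are the columns of $\mathrm M_{n\times m}$.

\begin{lemma}\label{lem:arch}
Let $\Pi_\infty\subseteq\mathcal U_0$ be irreducible, and let $\eta:\wedge^n\fp\to\Pi_\infty$ be a nonzero $\OO(n)\times\SO(2)$-map. Then:
\begin{enumerate}
\item $\eta$ factors through the unique copy $N$ of $(2^m)$ in $\wedge^m\fp^+\otimes\wedge^m\fp^-$;
\item $\mu$ occurs once in $\Pi_\infty$, has minimal degree, and is the image of $\eta$;
\item $\Pi_\infty$ is unique up to isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K^\circ=\SO(n)\times\SO(2)$. We use the classification of \cite{VZ84}. As a $(\fg,K^\circ)$-module, $\Pi_\infty$ is a sum of conjugates of a module $A_\fq$, where $\fq=\mathfrak l\oplus\fu$ is a $\theta$-stable parabolic subalgebra. The cohomology of $A_\fq$ begins in degree $\dim(\fu\cap\fp)$. By Lemma \ref{lem:middle} this degree is $n$. Every $K^\circ$-map $\wedge^n\fp\to A_\fq$ then factors through the $K^\circ$-type generated by the line $\wedge^n(\fu\cap\fp)$, which has multiplicity one in $\wedge^n\fp$ and in $A_\fq$.

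The weights of $\fp$ are $\pm\varepsilon_i\pm\delta$ with $1\le i\le m$. Let $\fq$ be defined by $(x_1,\dots,x_m;y)$. Then $\dim(\fu\cap\fp)=n$ means that $|x_i|\ne|y|$ for all $i$. Let $b$ be the number of $i$ with $|x_i|>|y|$. After possibly exchanging $\fp^+$ and $\fp^-$, which are both copies of $\C^n$, we have
\[
\fu\cap\fp^+=U^\perp,\qquad\fu\cap\fp^-=U,
\]
for an isotropic subspace $U\subseteq\C^n$ of dimension $b$.

Suppose that $b<m$. The reflection in a non-isotropic vector of $U^\perp$ acts by $-1$ on $\wedge^{n-b}U^\perp\otimes\wedge^bU$. So this line generates the $\OO(n)$-type $(2^b)\otimes\det$, whose diagram has $n-b>m$ rows. Through $\eta$ this type occurs in $\Pi_\infty$. But all types of $\Pi_\infty$ occur in $\mathcal F$ by Lemma \ref{lem:nonzero}, which contradicts (F1). Hence $b=m$, and (i) follows.

Now $\fu\cap\fp=U\otimes\C^2$ is stable under $\OO(2)$, while a reflection in $\OO(n)$ changes the isomorphism class of $A_\fq$. So exactly two irreducible $(\fg,K_\infty)$-modules contain $A_\fq$. Their lowest types are $(2^m)\boxtimes\mathbf 1$ and $(2^m)\boxtimes\det$, of degrees $2m$ and $2m+2$.

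Choose coordinates so that $U$ has weights $\varepsilon_1,\dots,\varepsilon_m$. Any other $K^\circ$-type of $A_\fq$ has highest weight $2\sum_i\varepsilon_i$ plus a sum of $k\ge1$ weights $\varepsilon_i\pm\delta$. The corresponding $\OO(n)$-diagram has $2m+k$ boxes, and for $k=1$ the $\SO(2)$-weight is nonzero. So these types have degree at least $2m+2$. In both modules the lowest type therefore has minimal degree. The type $(2^m)\boxtimes\det$ has $m+2$ rows in total, and is excluded by (F2), (F3) and Lemma \ref{lem:nonzero}. This proves (ii) and (iii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:span}}
We showed in \S\ref{ss:lifts} that $\pi$ is of theta type. Let $\xi_1,\dots,\xi_n$ be the standard basis of $(\fp^+)^*$. Up to a nonzero constant, the Kudla--Millson form is
\[
\varphi_{\rm KM}=\bigwedge_{j=1}^m\Bigl(\sum_{a=1}^nz_{aj}\xi_a\Bigr)\wedge\Bigl(\sum_{a=1}^nz_{aj}\overline\xi_a\Bigr)\in\Hom_{\OO(n)\times\SO(2)}(\wedge^n\fp,\mathcal F).
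\]
It sends $(w_1\wedge\dots\wedge w_m)^{\otimes2}\in N$ to $\pm\det\bigl((w_i,z_j)\bigr)^2$. So it restricts to an isomorphism $N\to\mathcal J_\mu$.

Let $0\ne\eta\in M_\pi^+$. By \eqref{eq:Mplus} and Lemma \ref{lem:arch}, $\eta$ takes values in a single irreducible $\Pi_\infty\subseteq\mathcal U_0$, and maps $N$ isomorphically onto its $\mu$-type. By Lemma \ref{lem:nonzero} we can choose $\varphi\in\sS$ and $v\in\pi$ such that
\[
B(\phi,u)=I(\phi\otimes\varphi,u(v))
\]
is nonzero on $\mathcal F\otimes\Pi_\infty$. By (F3), the bilinear map $B(\varphi_{\rm KM}(\cdot),\eta(\cdot))$ on $N\times N$ is nonzero. The wedge product $N\times N\to\wedge^{2n}\fp\cong\C$ is nondegenerate and $\OO(n)$-invariant. By Schur's lemma, our bilinear map is this wedge product multiplied by a nonzero automorphic form $F$ on $\Sp_{2m}$.

Let $\eta_v$ be the cuspidal harmonic $n$-form attached to $v\otimes\eta$, at a level fixing $v$ and $\varphi$. Summing over dual bases of $N$ shows that
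\[
\int\theta(\varphi_{\rm KM}\otimes\varphi)\wedge\eta_v
\]
is a nonzero multiple of $F$. By \cite[Theorem 2]{KM90}, this integral corresponds to a holomorphic Siegel modular form. For $T\ge0$, its $T$-th Fourier coefficient is the integral of $\eta_v\wedge\Omega^{m-\mathrm{rank}\,T}$ over the special cycle of index $T$, where $\Omega$ is the invariant Euler form. Now $\eta_v\wedge\Omega$ is a $\pi$-isotypic cuspidal harmonic form of degree $n+2$, so it vanishes by Lemma \ref{lem:middle}. Hence
\[
\int_{Z(T,\varphi)}\eta_v\ne0\qquad\text{for some }T>0 .
\]

Since $\pi$ is self-dual, this period depends only on $z_T(\varphi)$. We have shown that the Poincar\'e pairing embeds $M_\pi^+$ into the dual of $M_\pi^{\rm sp}$. On the other hand $M_\pi^{\rm sp}\subseteq M_\pi^+$ by Lemma \ref{lem:plus}. So the two spaces are equal. \qed

\section{The proof of the main theorem}\label{s:proof}

\subsection{The proof of Theorem \ref{thm:main}}
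By Proposition \ref{prop:span}, $M_\pi^+=M_\pi^{\rm sp}\subseteq M_{\pi,1}$. Since $\Phi$ commutes with $r_M$, we obtain
\[
M_{\pi,1}=M_\pi^{\rm sp}\oplus(M_{\pi,1}\cap M_\pi^-).
\]
By Proposition \ref{prop:invertible}, $\Phi$ is the identity on $M_{\pi,1}$ and $P$ is an automorphism of it. By \eqref{eq:swap}, $P$ exchanges the two summands. Hence $M_{\pi,1}\cap M_\pi^-=P(M_\pi^{\rm sp})$. Tensoring with $\pi^K$ and using Corollary \ref{cor:double} gives
\[
\Tate_\pi=Z_\pi\oplus P(Z_\pi)\subseteq A_\pi\subseteq\Tate_\pi .
\]
This proves (i).

The Poincar\'e pairing on $H_\pi$ is the product of the invariant pairing on $\pi$ and a pairing on $M_\pi$. It is invariant under $r$, and the first factor is invariant under $\pi^+(r)$ because $\pi^+$ is self-dual. So $r_M$ is an isometry, and $M_\pi^+$ is orthogonal to $M_\pi^-$. This gives $\langle a,Pb\rangle=0$. The adjoint of $P$ is ${}^tP=(-1)^mP$. By Proposition \ref{prop:invertible},
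\[
\langle Pa,Pb\rangle=(-1)^m\langle a,P^2b\rangle=c_p(\pi)\langle a,b\rangle .
\]
This proves (ii). \qed

\subsection{The proof of Corollary \ref{cor:density}}
Each $\tau_i$ is self-dual, and regular algebraic up to a half-integral twist. Fix an auxiliary prime $l$. By \cite[Theorem 2.1.1]{BLGGT14}, the $\tau_i$ are tempered at unramified primes, and there is a representation
\[
\rho:\mathrm{Gal}(\overline\Q/\Q)\to\mathrm{GL}_{2m+1}(\overline\Q_l)
\]
with Hodge--Tate weights $m,m-1,\dots,-m$, whose Frobenius eigenvalues are the Satake eigenvalues of $\tau_1\boxplus\dots\boxplus\tau_k$. In particular $\pi_p$ is tempered for almost all $p$.

Let $\mathcal G^\circ$ be the identity component of the Zariski closure of the image of $\rho$. It contains the Hodge--Tate cocharacter \cite{Sen73}, and so it contains elements for which $1$ is a simple eigenvalue. The elements for which $1$ is a multiple eigenvalue thus form a proper closed subvariety $\mathcal Y\subset\mathcal G^\circ$. Every nonempty open subset of $\mathcal G^\circ\cap\mathrm{im}\,\rho$ is Zariski dense in $\mathcal G^\circ$. So $\mathcal Y$ meets the $l$-adic Lie group $\mathrm{im}\,\rho$ in a closed analytic subset with empty interior, which has measure zero. By the Chebotarev density theorem, the primes with $\rho(\mathrm{Frob}_p)\in\mathcal Y$ have density zero.

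Choose a finite Galois extension $E/\Q$ containing $\sqrt{\mathrm{disc}\,V}$, such that $\rho(\mathrm{Gal}(\overline\Q/E))$ lies in $\mathcal G^\circ$ and is trivial modulo $l^2$ on a stable lattice. Let $p$ split completely in $E$, with $\rho(\mathrm{Frob}_p)\notin\mathcal Y$. Apart from finitely many such $p$, the space $V_p$ is split and $K$ is hyperspecial at $p$.

The only root of unity which can be an eigenvalue of $\rho(\mathrm{Frob}_p)$ is $1$. It does occur, because the eigenvalues are odd in number and stable under inversion, and it occurs only once. Hence $\pi$ is $p$-general and no $\beta_j$ is a root of unity. So Theorem \ref{thm:main} applies. By Corollary \ref{cor:eigen}, a class in $H_\pi$ fixed by a power of Frobenius lies in $\Tate_\pi$, and is therefore algebraic. \qed

\begin{thebibliography}{BLGGT14}
\bibitem[Art13]{Art13} J.~Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
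\bibitem[BLGGT14]{BLGGT14} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[BMM17]{BMM17} N.~Bergeron, J.~Millson and C.~M\oe glin, \emph{Hodge type theorems for arithmetic manifolds associated to orthogonal groups}, Int. Math. Res. Not. (2017).
\bibitem[Bor81]{Bor81} A.~Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie groups, Progr. Math. 14, 1981.
\bibitem[BC83]{BC83} A.~Borel and W.~Casselman, \emph{$L^2$-cohomology of locally symmetric manifolds of finite volume}, Duke Math. J. 50 (1983).
\bibitem[B\"ul02]{Bul02} O.~B\"ultel, \emph{The congruence relation in the non-PEL case}, J. Reine Angew. Math. 544 (2002).
\bibitem[FC90]{FC90} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[GJS09]{GJS09} D.~Ginzburg, D.~Jiang and D.~Soudry, \emph{Poles of $L$-functions and theta liftings for orthogonal groups}, J. Inst. Math. Jussieu 8 (2009), 693--741.
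\bibitem[GHN19]{GHN19} U.~G\"ortz, X.~He and S.~Nie, \emph{Fully Hodge--Newton decomposable Shimura varieties}, Peking Math. J. 2 (2019).
\bibitem[HZ01]{HZ01} M.~Harris and S.~Zucker, \emph{Boundary cohomology of Shimura varieties III}, M\'em. Soc. Math. Fr. 85 (2001).
\bibitem[HTX17]{HTX17} D.~Helm, Y.~Tian and L.~Xiao, \emph{Tate cycles on some unitary Shimura varieties mod $p$}, Algebra Number Theory 11 (2017).
\bibitem[Hon19]{Hon19} S.~Hong, \emph{On the Hodge--Newton filtration for $p$-divisible groups of Hodge type}, Math. Z. 291 (2019); arXiv:1606.06398.
\bibitem[HP17]{HP17} B.~Howard and G.~Pappas, \emph{Rapoport--Zink spaces for spinor groups}, Compos. Math. 153 (2017).
\bibitem[How89]{How89} R.~Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. 2 (1989).
\bibitem[Jan90]{Jan90} U.~Jannsen, \emph{Mixed motives and algebraic $K$-theory}, Lecture Notes in Math. 1400, 1990.
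\bibitem[KV78]{KV78} M.~Kashiwara and M.~Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978).
\bibitem[Kis10]{Kis10} M.~Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Kis17]{Kis17} M.~Kisin, \emph{Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. 30 (2017).
\bibitem[Kud97]{Kud97} S.~Kudla, \emph{Algebraic cycles on Shimura varieties of orthogonal type}, Duke Math. J. 86 (1997).
\bibitem[KM90]{KM90} S.~Kudla and J.~Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).
\bibitem[Lee20]{Lee20} S.~Y.~Lee, \emph{Eichler--Shimura relations for Shimura varieties of Hodge type}, arXiv:2006.11745.
\bibitem[LZ22]{LZ22} C.~Li and W.~Zhang, \emph{On the arithmetic Siegel--Weil formula for GSpin Shimura varieties}, Invent. Math. 228 (2022); arXiv:2106.15038.
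\bibitem[Li18]{Li18} H.~Li, \emph{Congruence relations of GSpin Shimura varieties}, arXiv:1812.11261.
\bibitem[MP16]{MP16} K.~Madapusi Pera, \emph{Integral canonical models for spin Shimura varieties}, Compos. Math. 152 (2016).
\bibitem[MP19]{MP19} K.~Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
\bibitem[MVW87]{MVW87} C.~M\oe glin, M.-F.~Vign\'eras and J.-L.~Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, 1987.
\bibitem[MW95]{MW95} C.~M\oe glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem[Moo04]{Moo04} B.~Moonen, \emph{Serre--Tate theory for moduli spaces of PEL type}, Ann. Sci. \'Ec. Norm. Sup\'er. 37 (2004).
\bibitem[Nek18]{Nek18} J.~Nekov\'a\v r, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
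\bibitem[Pau05]{Pau05} A.~Paul, \emph{On the Howe correspondence for symplectic-orthogonal groups}, J. Funct. Anal. 228 (2005).
\bibitem[Sen73]{Sen73} S.~Sen, \emph{Lie algebras of Galois groups arising from Hodge--Tate modules}, Ann. of Math. 97 (1973).
\bibitem[SZ15]{SZ15} B.~Sun and C.-B.~Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. 28 (2015).
\bibitem[TX19]{TX19} Y.~Tian and L.~Xiao, \emph{Tate cycles on some quaternionic Shimura varieties mod $p$}, Duke Math. J. 168 (2019).
\bibitem[vdH26]{vdH26} T.~van den Hove, \emph{Cycles on splitting models of Shimura varieties}, arXiv:2603.08870.
\bibitem[VZ84]{VZ84} D.~Vogan and G.~Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compos. Math. 53 (1984).
\bibitem[XZ17]{XZ17} L.~Xiao and X.~Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.
\end{thebibliography}

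\end{document}
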